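\documentclass{amsart}

\usepackage{amssymb}
\usepackage{enumerate}
\usepackage{hyperref}

\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem*{theorem*}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{problem}[theorem]{Problem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{fact}[theorem]{Fact}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\Lip}{Lip}
\DeclareMathOperator{\re}{Re}
\newcommand{\N}{\mathbb{N}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\iA}{\mathcal{A}}
\newcommand{\iF}{\mathcal{F}}
\newcommand{\iG}{\mathcal{G}}
\newcommand{\iK}{\mathcal{K}}
\newcommand{\iM}{\mathcal{M}}
\newcommand{\iQ}{\mathcal{Q}}
\newcommand{\eps}{\varepsilon}

\begin{document}

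\title{Uniform dimension results \\ for Weierstrass functions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Kaufman proved that planar Brownian motion doubles the dimension of all sets of times at once, and Balka and Peres obtained analogues for real-valued fractional Brownian motion. We prove such theorems for the deterministic functions
\[W(t)=\sum_{n\geq 0} b^{-\alpha n}\phi(b^n t),\]
where $b\geq 2$ is an integer, $0<\alpha<1$, and $\phi\colon \R\to\R^d$ is periodic and analytic. Assume that no projection of $W$ to a line is Lipschitz, and let $D\subset[0,1]$ be closed and $\times b$-invariant. We show that $\dim W(A)=(1/\alpha)\dim A$ for all $A\subset D$ iff $\dim D\leq \alpha d$, for both Hausdorff and packing dimension. In particular, the curve $\sum 2^{-n/2}\exp(2\pi i2^nt)$ doubles the dimension of every set. If $d=1$ then every level set of $W$ has upper Minkowski dimension at most $1-\alpha$, and the graph has Assouad dimension $2-\alpha$.

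The same method proves the conjecture on the graph of the classical Weierstrass function in full: for every real $b>1$, every $0<\alpha<1$, and every sequence of phases $\theta_n$, the graph of $\sum b^{-\alpha n}\cos 2\pi(b^nt+\theta_n)$ has Hausdorff dimension $2-\alpha$.
\end{abstract}

\maketitle

\section{Introduction}

We write $\dim_H$, $\dim_P$, $\overline{\dim}_M$, and $\dim_A$ for Hausdorff, packing, upper Minkowski, and Assouad dimension. When we write $\dim$ for a subset of Euclidean space, either of the first two may be taken. A formula for the dimension of images is \emph{uniform} if it holds for all subsets of the domain simultaneously. The model for such results is the following theorem from \cite{Ka}.

\begin{theorem*}[Kaufman]
A planar Brownian motion $\mathbf{B}$ almost surely satisfies $\dim \mathbf{B}(A)=2\dim A$ for every $A\subset[0,1]$.
\end{theorem*}

The same is true with the factor $1/\alpha$ for fractional Brownian motion of index $\alpha$ in $\R^d$ when $\alpha d\geq 1$, see \cite{MP} and the references in \cite{BP2}. Real-valued paths have large level sets, so there the set of times must be restricted. This was done in \cite{BP2}.

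\begin{theorem*}[Balka and Peres]
Let $B$ be a real-valued fractional Brownian motion of index $\alpha$, and let $D\subset[0,1]$ have modified Assouad dimension at most $\alpha$. Then, almost surely, $\dim B(A)=(1/\alpha)\dim A$ for every $A\subset D$.
\end{theorem*}

From this they derived a second proof of a restriction theorem of \cite{ABMP}.

\begin{theorem*}[Angel, Balka, M\'ath\'e, and Peres]
Let $B$ be as above. Almost surely, every set on which $B$ is H\"older continuous with an exponent larger than $\alpha$ has Hausdorff dimension at most $1-\alpha$.
\end{theorem*}

All of these theorems come from one estimate: only a few short time intervals are mapped close to any given value. For random paths the estimate is a consequence of local nondeterminism, and for curves like those of Hilbert and von Koch it holds by construction. We are interested in the classical deterministic counterparts of fractional Brownian motion, for which neither reason is available. Let $b>1$ and $0<\alpha<1$, and let $\phi\colon\R\to\R^d$ be real analytic with period $1$. The \emph{Weierstrass function}
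\begin{equation}\label{eq:W}
W(t)=\sum_{n=0}^{\infty} b^{-\alpha n}\phi(b^nt)
\end{equation}
is $\alpha$-H\"older continuous. Weierstrass's example is $\phi(t)=\cos 2\pi t$.

\bigskip

Even the size of the graph of $W$ is a delicate question. For the cosine, Mandelbrot \cite{Ma} conjectured that its Hausdorff dimension is $2-\alpha$. Kaplan, Mallet-Paret, and Yorke \cite{KMY} found this value for the Minkowski dimension, and Przytycki and Urba\'nski \cite{PU} showed that the Hausdorff dimension exceeds $1$. Hunt \cite{Hu} proved the formula after adding independent uniform random phases to the terms. For integer $b$ the conjecture was proved in a range of parameters by Bara\'nski, B\'ar\'any, and Romanowska \cite{BBR}, and for all $\alpha$ by Shen \cite{Sh}. The strongest result in this direction is from \cite{RS}; see \cite{RS2} for vector-valued functions.

\begin{theorem*}[Ren and Shen]
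If $b\geq 2$ is an integer and $d=1$, then either $W$ is real analytic or its graph has Hausdorff dimension $2-\alpha$.
\end{theorem*}

These are results about typical points. Bounds for \emph{all} level sets were obtained for prevalent H\"older functions in \cite{ABK} and for prevalent Lipschitz generators $\phi$ in \cite{BKM}, but they do not apply to a given $\phi$. The Assouad dimension of the graph is asked for in \cite[Chapter~17]{Fr}. We consider two problems which, as far as we know, have remained open.

\begin{problem}\label{p:uniform}
Do the above uniform theorems hold for Weierstrass functions?
\end{problem}

\begin{problem}\label{p:graph}
Is Mandelbrot's conjecture true for non-integer $b$? Does Hunt's theorem hold for every sequence of phases?
\end{problem}

We solve Problem~\ref{p:uniform} for integer $b$ and invariant sets of times, and we solve Problem~\ref{p:graph} completely.

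\begin{definition}
Let $b\geq 2$ be an integer. We call $W$ \emph{non-degenerate} if $\langle v,W\rangle$ is not Lipschitz for any $v\in\R^d\setminus\{0\}$. A non-empty closed set $D\subset[0,1]$ is \emph{invariant} if $bD\subset D+\Z$.
\end{definition}

The interval $[0,1]$ is invariant, and so are the sets obtained by forbidding some words in base $b$. The generators $\cos 2\pi t$ and $\exp(2\pi it)$ give non-degenerate functions, since the Fourier coefficient of $\langle v,W\rangle$ at $b^n$ has order $b^{-\alpha n}$.

\begin{theorem}\label{t:main}
Let $b\geq 2$ be an integer, let $W\colon\R\to\R^d$ be non-degenerate, and let $D$ be invariant. The following are equivalent:
\begin{enumerate}[(i)]
\item $\dim_H W(A)=(1/\alpha)\dim_H A$ for all $A\subset D$,
\item $\dim_P W(A)=(1/\alpha)\dim_P A$ for all $A\subset D$,
\item $\dim_H D\leq \alpha d$.
\end{enumerate}
\end{theorem}

For $d=1$ this is the analogue of the theorem of Balka and Peres. For $d=2$ and $D=[0,1]$ we obtain the analogue of Kaufman's theorem.

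\begin{corollary}
Let $b\geq 2$ be an integer and $1/2\leq\alpha<1$. Then the curve $W(t)=\sum_{n\geq0} b^{-\alpha n}\exp(2\pi ib^nt)$ satisfies
\[\dim W(A)=(1/\alpha)\dim A \quad \textrm{for all } A\subset[0,1].\]
\end{corollary}

Theorem~\ref{t:main} follows from a counting estimate, which is also uniform over all smoother perturbations of $W$.

\begin{theorem}\label{t:count}
Let $b$, $W$, and $D$ be as in Theorem~\ref{t:main}, and let
\[s=\max\{0,\dim_H D-\alpha d\}.\]
For all $\beta\in(\alpha,1]$ and $M,\eps>0$ there is a $C<\infty$ with the following property. If $n\in\N$ and $g\colon[0,1]\to\R^d$ is $\beta$-H\"older continuous with constant at most $M$, then
\[\{t\in D: |W(t)-g(t)|\leq b^{-\alpha n}\}\]
meets at most $Cb^{(s+\eps)n}$ of the $b$-adic intervals of length $b^{-n}$.
\end{theorem}

\begin{corollary}\label{c:real}
Let $b\geq 2$ be an integer and $d=1$. If $W$ is not Lipschitz, then the following hold on $[0,1]$.
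\begin{enumerate}[(i)]
\item If $W|_A$ is $\beta$-H\"older continuous for some $\beta>\alpha$, then $\overline{\dim}_M A\leq 1-\alpha$. In particular, this bound holds for every level set.
\item If $W|_A$ has bounded variation, then $\dim_H A\leq\max\{\alpha,1-\alpha\}$.
\item The graph of $W$ has Hausdorff and Assouad dimension $2-\alpha$.
\end{enumerate}
\end{corollary}

Our answer to Problem~\ref{p:graph} needs no arithmetic assumption.

\begin{theorem}\label{t:graph}
Let $b>1$ be real, let $0<\alpha<1$, and let $\theta_0,\theta_1,\dots$ be arbitrary real numbers. Then the graph of
\[t\mapsto \sum_{n=0}^{\infty} b^{-\alpha n}\cos 2\pi(b^nt+\theta_n)\]
over any non-trivial interval has Hausdorff dimension $2-\alpha$.
\end{theorem}

We do not know whether the uniform results extend to all $b$.

\begin{problem}
Does Corollary~\ref{c:real} hold for $\phi(t)=\cos 2\pi t$ and non-integer $b$?
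\end{problem}

Both main theorems rest on one observation. Magnify the distribution of the values of $W$ around a typical value. We show that the resulting picture forgets the distant past, by which we mean the low frequencies. Hence, if we change the past, the old and the new distribution look alike around corresponding points. If the picture is invariant under translations, the dimension is full. Otherwise matching the two pictures reveals the difference of the two values. This difference, or a combination of such differences, is a smooth function of time, so the time is revealed as well.

Several ingredients have a history. Magnification dynamics, and the passage from large fibers to invariant measures, are due to Furstenberg \cite{Fu2}. Uniform bounds for slices of self-similar sets were proved by Shmerkin \cite{Shm} and Wu \cite{Wu1}. Our key theorem takes the role that Hochman's inverse theorem \cite{Ho} has in \cite{BHR} and \cite{RS}, and it is related to the projection theorem of Wu \cite{Wu2}. Its proof uses none of these results; it studies the stabilizer of a limit measure, as in the measure rigidity theory of Katok and Spatzier \cite{KS}. The fiber entropy of Section~\ref{s:main} is that of Feng and Hu \cite{FH}, and the last step of Section~\ref{s:graph} is a form of the local entropy averages of Hochman and Shmerkin \cite{HS}.

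\bigskip

Section~\ref{s:prel} collects notation and standard facts. In Section~\ref{s:key} we prove the key result, Theorem~\ref{t:key}, for abstract stationary systems. We apply it to integer $b$ in Section~\ref{s:main}, where Theorems~\ref{t:main} and \ref{t:count} and Corollary~\ref{c:real} are proved. Section~\ref{s:graph} contains the proof of Theorem~\ref{t:graph} and is independent of Section~\ref{s:main}.

\section{Preliminaries}\label{s:prel}

For the definitions of the dimensions and for the mass distribution principle see \cite{Fa} and \cite{Fr}. Throughout the paper
\[\lambda=b^{-\alpha},\qquad \chi=\log(1/\lambda),\qquad e(x)=\exp(2\pi ix).\]
Note that $\lambda<1<\lambda b$. The next fact is \cite[Proposition~III.1]{Fu1}.

\begin{fact}\label{f:Fu}
If $D$ is invariant then $\overline{\dim}_M D=\dim_H D$.
\end{fact}

We denote Shannon entropy by $H$ and mutual information by $I$, both with natural logarithms. For $y\in\R^d$ let $[y]_n=\lfloor\lambda^{-n}y\rfloor\in\Z^d$, taken coordinatewise. An entropy involving $[Y]_n$ changes by $O(1)$ if the grid is translated, rotated, or rescaled by a bounded factor, or if $Y$ is changed by $O(\lambda^n)$. We use this without comment. Conditioning on the indicator of an event gives the following.

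\begin{fact}\label{f:ent}
Assume that, given a $\sigma$-algebra $\iA$, a random variable $Z$ has at most $M$ possible values on an event $G$ and at most $M'$ on its complement. Then
\[H(Z\mid\iA)\leq \log 2+\P(G)\log M+\P(G^c)\log M'.\]
\end{fact}

Let $f_0(x)=\max\{0,1-|x|\}$, and let $\iM$ be the set of Radon measures $\tau$ on $\R^d$ with $\int f_0\,\mathrm{d}\tau=1$, endowed with vague convergence. For a suitable sequence of compactly supported Lipschitz functions $f_i$, the formula
\[\rho(\tau,\tau')=\sum_{i\geq 1}2^{-i}\min\Big\{1,\Big|\int f_i\,\mathrm{d}\tau-\int f_i\,\mathrm{d}\tau'\Big|\Big\}\]
defines a complete separable metric for this topology. We write $\tau\propto\tau'$ if $\tau$ is a positive multiple of $\tau'$. For a Radon measure $\mu$, a point $y\in\supp\mu$, and $r>0$, let $\mu_{y,r}\in\iM$ be the normalized image of $\mu$ under $x\mapsto(x-y)/r$.

\begin{fact}\label{f:vague}
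Let $c_i>0$ and $z_i\to z$. If $\tau_i\to\tau\neq0$ and $c_i\tau_i(\cdot+z_i)\to\tau'\neq 0$ vaguely, then $\tau'\propto\tau(\cdot+z)$.
\end{fact}

\begin{proof}
We have $\tau_i(\cdot+z_i)\to\tau(\cdot+z)$. Testing against a function with positive integral for both limits shows that $c_i$ converges in $(0,\infty)$.
\end{proof}

\section{A key theorem}\label{s:key}

In this section we prove a dichotomy for stationary systems, Theorem~\ref{t:key}. Its statement requires two definitions.

\begin{definition}
Let $T$ be an invertible ergodic measure preserving map of a standard probability space $(\Omega,\P)$. Let $\iF_0$ be a $\sigma$-algebra such that $\iF_n=T^{-n}\iF_0$ increases with $n$. A bounded random variable $Y\colon\Omega\to\R^d$ is a \emph{scaling variable} if $Y-\lambda\, Y\circ T$ is $\iF_1$-measurable.
\end{definition}

Iterating the definition, for every $n\in\N$ we obtain an $\iF_n$-measurable $A_n$ with
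\begin{equation}\label{eq:An}
Y=A_n+\lambda^n\,Y\circ T^n.
\end{equation}
In particular $H([Y]_n\mid\iF_n)=O(1)$. The numbers $H_n=H([Y]_n\mid\iF_0)$ satisfy
\begin{equation}\label{eq:super}
\begin{split}
H_{n+L}-H_n&=H([Y]_{n+L}\mid [Y]_n,\iF_0)+O(1)\\
&\geq H([Y]_{n+L}\mid\iF_n)-O(1)=H_L-O(1).
\end{split}
\end{equation}
Therefore the \emph{entropy dimension}
\[\dim_e Y=\lim_{n\to\infty}\frac{H_n}{\chi n}\in[0,d]\]
exists. A linear image of a scaling variable is again a scaling variable.

\begin{definition}
For each $N$ let $\P_N$ be the law of a pair $(\omega,\omega')$ both of whose marginals are $\P$. These couplings are \emph{asymptotic} if for every measurable $E\subset\Omega$
\[\lim_{N\to\infty}\frac1N\sum_{n<N}\P_N(T^n\omega\in E,\ T^n\omega'\notin E)=0.\]
We use primes for objects evaluated at $\omega'$.
\end{definition}

As the marginals are fixed, it suffices to check this on a generating algebra.

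\begin{theorem}\label{t:key}
Every scaling variable $Y$ has at least one of the following properties.
\begin{enumerate}[(a)]
\item There is a linear subspace $V\neq\{0\}$ of $\R^d$ such that
\[\dim_e Y\geq\dim V+\dim_e \pi Y,\]
where $\pi$ is the orthogonal projection onto $V^{\perp}$.
\item For all asymptotic couplings $\P_N$, the entropy computed under $\P_N$ satisfies
\[H([Y']_N\mid [Y]_N,\iF_0,\iF_0')=o(N).\]
\end{enumerate}
\end{theorem}

Let $\mu$ be the conditional law of $Y$ given $\iF_0$, and let $\mu^{j}$ be its conditional law given $\iF_j$. We study the random measures
\[\zeta_n=\mu_{Y,\lambda^n}\in\iM.\]
By \eqref{eq:An} we have
\begin{equation}\label{eq:shift}
\zeta_k\circ T^{j}=\mu^{j}_{Y,\lambda^{j+k}}.
\end{equation}
We will also use random grids. Let $R>0$, let $K$ be a positive integer, and let $u$ be uniform in $[0,1)^d$ and independent of $\omega$. Let $C_n$ be the cube containing $Y$ in the grid with vertices $R\lambda^n(u+\Z^d)$. Divide $C_n$ into $K^d$ equal cubes, and let $C_n^*$ be the one containing $Y$. Define
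\[\Delta_n=H(C_n^*\mid C_n,u,\iF_0)\in[0,d\log K].\]

\begin{lemma}\label{l:limit}
There is a measurable $\tau\colon\Omega\to\iM$ such that $\rho(\zeta_n,\tau\circ T^n)\to0$ in probability.
\end{lemma}

\begin{proof}
The law of the random grid is translation invariant. Hence \eqref{eq:An} gives $H(C_n^*\mid C_n,u,\iF_{n-k})=\Delta_k$ for $n\geq k$, and so
\[\Delta_n-\Delta_k=I(C_n^*;\iF_{n-k}\mid C_n,u,\iF_0)\geq 0.\]
Thus $\Delta_n$ is monotone and bounded, so it converges. Let $\nu$ and $\tilde\nu$ be the normalized restrictions of $\mu$ and $\mu^{n-k}$ to $C_n$. These are the conditional laws of $Y$ given $(C_n,u,\iF_0)$ and given $(C_n,u,\iF_{n-k})$. Let $q$ and $\tilde q$ be the vectors of masses that they assign to the $K^d$ small cubes. Pinsker's inequality yields
\begin{equation}\label{eq:Pinsker}
\E\|q-\tilde q\|_1\leq\sqrt{2(\Delta_n-\Delta_k)}\to0\quad\textrm{as } k\to\infty,\textrm{ uniformly in } n\geq k.
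\end{equation}

Fix a compactly supported Lipschitz function $f$ and $\eps>0$. Let $\hat f(x)=f((x-Y)/\lambda^n)$, and define $\hat f_0$ in the same way. Choose $R\geq1$ so large that the supports of $\hat f$ and $\hat f_0$ lie in $C_n$ with probability at least $1-\eps$. On this event \eqref{eq:shift} gives
\begin{equation}\label{eq:ratio}
\int f\,\mathrm{d}\zeta_n=\frac{\int\hat f\,\mathrm{d}\nu}{\int\hat f_0\,\mathrm{d}\nu},\qquad
\int f\,\mathrm{d}(\zeta_k\circ T^{n-k})=\frac{\int\hat f\,\mathrm{d}\tilde\nu}{\int\hat f_0\,\mathrm{d}\tilde\nu}.
\end{equation}
Split $C_n$ into $O(R^d)$ cubes of diameter at most $\lambda^n/2$. The one containing $Y$ has $\nu$-mass at most $\eta$ with probability $O(\eta R^d)$, and likewise for $\tilde\nu$. Hence, with probability at least $1-\eps$, both denominators exceed a positive constant depending only on $d$, $R$, and $\eps$. Moreover
\[\Big|\int\hat f\,\mathrm{d}\nu-\int\hat f\,\mathrm{d}\tilde\nu\Big|\leq\|f\|_\infty\|q-\tilde q\|_1+2\Lip(f)\sqrt d\,R/K,\]
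and the same holds for $f_0$. Choose $K$ large, and then $k$ large according to \eqref{eq:Pinsker}. Then the two ratios in \eqref{eq:ratio} differ by at most $\eps$ with probability at least $1-3\eps$, for all $n\geq k$.

It follows that $\zeta_n\circ T^{-n}$ is a Cauchy sequence in probability. Its limit is the required $\tau$.
\end{proof}

For a non-zero Radon measure $\tau$ define its \emph{stabilizer} by
\[V(\tau)=\{z\in\R^d:\tau(\cdot+z)\propto\tau\}.\]
By Fact~\ref{f:vague} the set $\{(\tau,z): \tau\in\iM,\ z\in V(\tau)\}$ is closed. Thus $V(\tau)$ is a closed subgroup, and it is a Borel function of $\tau$ with values in the Chabauty space of closed subgroups.

\begin{lemma}\label{l:stab}
There is a linear subspace $V$ such that, almost surely, $V(\tau)=V$, the measure $\tau$ is invariant under translations by $V$, and $0\in\supp\tau$.
\end{lemma}

\begin{proof}
Let $S(x)=x/\lambda$. Clearly $\zeta_{n+1}\propto S_*\zeta_n$. Composing with $T^{-n}$ and passing to the limit by Fact~\ref{f:vague}, we obtain
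\[\tau\circ T\propto S_*\tau\quad\textrm{almost surely}.\]
Hence $T$ multiplies the distance from $0$ to $\supp\tau$ by $1/\lambda$. This distance is finite and $T$ preserves its law, so it vanishes.

Similarly, $V(\tau\circ T)=\lambda^{-1}V(\tau)$. For any closed subgroup $G$ of $\R^d$, the groups $\lambda^{-n}G$ converge to the identity component of $G$. Therefore $V(\tau)$ has the same law as its identity component, so it is almost surely a linear subspace. It is then $T$-invariant, and by ergodicity it equals a constant $V$.

Finally, the factor of proportionality is continuous and multiplicative in $z$. So there is a random $w\in V$ with $\tau(\cdot+z)=\exp\langle w,z\rangle\,\tau$ for all $z\in V$. We have $w\circ T=\lambda w$, and thus $w=0$ almost surely.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:key}]
Let $V$ be the subspace of Lemma~\ref{l:stab}.

First assume that $V\neq\{0\}$; we prove (a). After a rotation $V$ is a coordinate subspace. Take $R=1$ and fix $K$. The chain rule gives
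\begin{equation}\label{eq:split}
\Delta_n=H(\pi C_n^*\mid C_n,u,\iF_0)+H(C_n^*\mid\pi C_n^*,C_n,u,\iF_0).
\end{equation}
As in \eqref{eq:super}, the first term is at least
\[H(\pi C_n^*\mid u,\iF_n)-O(1)=(\dim_e\pi Y+o(1))\log K,\]
where $o(1)\to0$ as $K\to\infty$, uniformly in $n$.

The second term is the expectation of a continuous function of the vector $q$ from the proof of Lemma~\ref{l:limit}. This vector consists of the relative $\zeta_n$-masses of the small cubes in $\lambda^{-n}(C_n-Y)$. The latter is a uniformly positioned unit cube around $0$, independent of $\omega$. For almost every position it has positive $\tau$-mass and all faces of its small cubes are $\tau$-null. As $\zeta_n\to\tau$ in law, $q$ converges in law to the corresponding vector for $\tau$. Since $\tau$ is invariant under $V$, the second term of \eqref{eq:split} tends to $\dim V\cdot\log K$ as $n\to\infty$.

Choose $L$ with $\chi L=\log K+O(1)$. Then $\Delta_n=H_{n+L}-H_n+O(1)$, and taking Ces\`aro means gives $\lim_n\Delta_n=\dim_eY\cdot\log K+O(1)$. Dividing \eqref{eq:split} by $\log K$ and letting first $n\to\infty$ and then $K\to\infty$ proves (a).

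\medskip

Now assume that $V=\{0\}$; we prove (b). Fix $L\in\N^+$ and $\eps>0$. Choose a compact set $\iK\subset\iM$ of measures with trivial stabilizer such that $\P(\tau\in\iK)>1-\eps$. We claim that there is an $\eta>0$ with the following property.

\begin{quote}
Let $\nu,\nu'$ be Radon measures and $r>0$. For $i=1,2$ let $y_i\in\supp\nu$, $y_i'\in\supp\nu'$, and $\tau_i\in\iK$ be such that both $\nu_{y_i,r}$ and $\nu'_{y_i',r}$ are within distance $\eta$ of $\tau_i$. If $|y_1-y_2|\leq\eta r$ and $|y_1'-y_2'|\leq\sqrt d\,r$, then $|y_1'-y_2'|\leq\lambda^Lr$.
\end{quote}

If not, take counterexamples with $\eta\to0$. Along a subsequence $\tau_1$ and $\tau_2$ converge in $\iK$, and $(y_2'-y_1')/r\to z\neq0$. Keep the names $\tau_1,\tau_2$ for the limits. Fact~\ref{f:vague} applied to $\nu$ gives $\tau_2\propto\tau_1$, and applied to $\nu'$ it gives $\tau_2\propto\tau_1(\cdot+z)$. Thus $z\in V(\tau_1)$, a contradiction.

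Let $G_n$ be the event that $\tau(T^n\omega)\in\iK$ and that both $\zeta_n(\omega)$ and $\zeta_n(\omega')$ are within distance $\eta$ of $\tau(T^n\omega)$. Apply the definition of asymptotic couplings to the $\tau$-preimages of finitely many sets of small diameter which cover most of the law of $\tau$. Together with Lemma~\ref{l:limit} this gives
\begin{equation}\label{eq:Gn}
\limsup_{N\to\infty}\frac1N\sum_{n<N}\P_N(G_n^c)\leq\eps.
\end{equation}
Let $\iG$ be generated by $[Y]_N$, $\iF_0$, and $\iF_0'$, and let $a_n=H([Y']_n\mid\iG)$. Choose $n_1$ with $\sqrt d\,\lambda^{n_1}\leq\eta$, and let $n\leq N-n_1$. We use the claim with $\nu=\mu$, $\nu'=\mu'$, and $r=\lambda^n$. It shows that, given $\iG$ and $[Y']_n$, the values of $Y'$ that are possible on $G_n$ form a set of diameter at most $\lambda^{n+L}$. Therefore Fact~\ref{f:ent} yields
\[a_{n+L}-a_n\leq H([Y']_{n+L}\mid[Y']_n,\iG)\leq O(1)+\P_N(G_n^c)\,d\chi L,\]
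where $O(1)$ depends only on $d$ and $\lambda$. For the remaining $n<N$ the left side is $O(L)$. We also have $\sum_{n<N}(a_{n+L}-a_n)\geq La_N-O(L^2)$. Hence \eqref{eq:Gn} implies that
\[\limsup_{N\to\infty}a_N/N\leq O(1/L)+\eps d\chi.\]
As $L$ and $\eps$ were arbitrary, (b) follows.
\end{proof}

\section{The uniform theorems}\label{s:main}

In this section $b\geq2$ is an integer and $W$ is non-degenerate. We begin by associating a scaling variable with $W$.

\begin{definition}
Let $T$ be the left shift on $\Sigma=\{0,\dots,b-1\}^{\Z}$, and let $\iF_n=\sigma(\omega_i:i\leq n)$. For $\omega\in\Sigma$ call $p=(\omega_0,\omega_{-1},\dots)$ its \emph{past}, and let
\[p_n=\sum_{i=0}^{n-1}\omega_{-i}b^i,\qquad t=\sum_{i=1}^{\infty}\omega_ib^{-i}.\]
Define
\[\Gamma_p(x)=\sum_{n=1}^{\infty}\lambda^{-n}\left(\phi\Big(\frac{x+p_n}{b^n}\Big)-\phi\Big(\frac{p_n}{b^n}\Big)\right)\quad\textrm{and}\quad Y(\omega)=W(t)+\Gamma_p(t).\]
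\end{definition}

Since $\lambda b>1$, the functions $\Gamma_p$ are uniformly Lipschitz on $\R$. They are holomorphic in a common strip and depend continuously on $p$, locally uniformly in that strip. In particular $Y$ is continuous. The shift replaces $t$ by $bt-\omega_1$ and $p_n$ by $\omega_1+bp_{n-1}$, where $p_0=0$. Substituting, we find
\begin{equation}\label{eq:rec}
Y-\lambda\,Y\circ T=\phi(\omega_1/b)+\Gamma_p(\omega_1/b).
\end{equation}
So $Y$ is a scaling variable for every ergodic measure on $\Sigma$.

Part (i) of the next lemma is due to Ren and Shen \cite{RS}. We include a short proof.

\begin{lemma}\label{l:trans}
\begin{enumerate}[(i)]
\item If $p\neq p'$ then $\Gamma_p-\Gamma_{p'}$ is not constant.
\item For every $i\in\N^+$ there are $c\in(0,1]$ and $C<\infty$ such that if $p_i\neq p_i'$, $y\in\R^d$, and $0<r\leq1$, then
\[\{x\in[0,1]:|\Gamma_{p'}(x)-\Gamma_p(x)-y|\leq r\}\]
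can be covered by $C$ intervals of length $Cr^c$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Let $\gamma=1/(\lambda b)<1$, and let $\sum_{k\neq 0}a_ke(kx)$ be the Fourier series of the derivative of $\phi$. For $q\in\Z[1/b]$, the number $e_q(p)=e(qp_n)$ is the same for all $n$ with $qb^n\in\Z$. We have the absolutely convergent expansion
\[\frac{\mathrm{d}}{\mathrm{d}x}\Gamma_p(x)=\sum_{q\in\Z[1/b]}c_q\,e_q(p)\,e(qx),\quad\textrm{where}\quad c_q=\sum_{n\geq1,\ qb^n\in\Z}\gamma^na_{qb^n}.\]
Suppose that $\Gamma_p-\Gamma_{p'}$ is constant for some $p\neq p'$. Then $e_q(p)=e_q(p')$ whenever $c_q\neq0$.

Assume that $c_q\neq0$ for some non-integer $q=k/b^j$. For non-integer $q$ we have $c_{q/b}=\gamma c_q$, so $c_{k/b^n}\neq0$ for all $n\geq j$. Thus $b^n$ divides $k(p_n-p_n')$ for all $n\geq j$. Given $m$, taking $n$ large shows that $b^m$ divides $p_n-p_n'$, so $p_m=p_m'$. This contradicts $p\neq p'$.

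Therefore $c_q=0$ for all non-integer $q$, and $\Gamma_p=\Gamma$ does not depend on $p$. By \eqref{eq:rec} the continuous function $F=W+\Gamma$ satisfies
\[F((x+j)/b)=\lambda F(x)+F_j\qquad(x\in[0,1],\ 0\leq j<b)\]
for some constants $F_j$. Summing increments gives $F(1)-F(0)=\lambda b(F(1)-F(0))$, so $F(1)=F(0)$. By iteration $F$ has zero increment over every $b$-adic interval, so it is constant on $[0,1]$. Then $W$ is Lipschitz, a contradiction.

(ii) The triples $(p,p',x)$ with $p_i\neq p_i'$ and $x\in[0,1]$ form a compact set. By (i) and analyticity, near each triple some coordinate $f$ of $\Gamma_{p'}-\Gamma_p$ satisfies $|f^{(k)}|\geq\eta$ for some $k\geq1$ and $\eta>0$. So it is enough to consider one interval on which this inequality holds. Suppose that it contains $k+1$ points at mutual distances at least $\delta$ at which $f$ is within $r$ of a given value. Their divided difference gives $\eta/k!\leq(k+1)r/\delta^k$, that is, $\delta=O(r^{1/k})$. Hence the set of such points is covered by $k$ intervals of length $O(r^{1/k})$.
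\end{proof}

\begin{definition}
For a $T$-invariant probability measure $\nu$ on $\Sigma$ define its \emph{entropy} and its \emph{fiber entropy} by
\[h(\nu)=H_\nu(\omega_1\mid\iF_0)\quad\textrm{and}\quad\kappa(\nu)=H_\nu(\omega_1\mid\iF_0,Y).\]
\end{definition}

\begin{lemma}\label{l:kappa}
If $\nu$ is ergodic then $\kappa(\nu)\leq\max\{0,h(\nu)-d\chi\}$.
\end{lemma}

\begin{proof}
Write $h=h(\nu)$, $\kappa=\kappa(\nu)$, and $\omega|_n=(\omega_1,\dots,\omega_n)$. Given $\iF_j$, the variables $Y$ and $Y\circ T^j$ determine each other. So the chain rule gives
\begin{equation}\label{eq:kk}
H(\omega|_n\mid\iF_0,Y)=n\kappa.
\end{equation}
Since $H([Y]_n\mid\iF_n)=O(1)$, we obtain
\[nh=H(\omega|_n\mid\iF_0)\geq H([Y]_n\mid\iF_0)+n\kappa-O(1),\]
and thus $\kappa\leq h-\chi\dim_eY$. It remains to prove that $\kappa>0$ implies $\dim_eY=d$. We use induction on $d$, the case $d=0$ being trivial.

Assume that $\kappa>0$ and that Theorem~\ref{t:key}~(a) holds. The variable $\pi Y$ is associated with $\pi W$, which is non-degenerate as a map into $V^\perp$. Its fiber entropy is at least $\kappa$. By induction $\dim_e\pi Y=d-\dim V$, so $\dim_eY=d$.

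We show that Theorem~\ref{t:key}~(b) is incompatible with $\kappa>0$. Define $\P_N$ by requiring that $\omega|_N=\omega'|_N$, and that $\omega$ and $\omega'$ are conditionally independent given this word. Testing on cylinder sets shows that these couplings are asymptotic.

The two pasts are unlikely to agree for long. Indeed, by Jensen's inequality, for all $N$ and $i$
\[\P_N(p_i=p_i')=\E\sum_w\nu(p_i=w\mid\omega|_N)^2\leq\E\sum_w\nu(p_i=w\mid\omega_1,\omega_2,\dots)^2=:\eps_i.\]
Here $\eps_i$ is the expected conditional probability of the observed word $(\omega_{1-i},\dots,\omega_0)$ given the future. By the chain rule and the ergodic theorem, this conditional probability is $\exp(-(h+o(1))i)$ almost surely. As $h\geq\kappa>0$, we have $\eps_i\to0$.

Fix $i$, let $c$ be given by Lemma~\ref{l:trans}~(ii), and let $k=\lfloor c\alpha N\rfloor$. Since $|t-t'|\leq b^{-N}$, we have
\[Y'-Y=\Gamma_{p'}(t)-\Gamma_p(t)+O(\lambda^N).\]
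Hence on the event $p_i\neq p_i'$, the data $p$, $p'$, $[Y]_N$, $[Y']_N$ leave a bounded number of possibilities for $\omega|_k$. Fact~\ref{f:ent} and Theorem~\ref{t:key}~(b) imply that
\begin{equation}\label{eq:upper}
H(\omega|_k\mid p,p',[Y]_N)\leq\eps_ik\log b+o(N).
\end{equation}
On the other hand, conditional independence gives
\[I(\omega;p')=I(\omega'|_N;p')=H(\omega|_N)-Nh=o(N).\]
Together with \eqref{eq:kk} this yields
\begin{equation}\label{eq:lower}
H(\omega|_k\mid p,p',[Y]_N)\geq H(\omega|_k\mid p,Y)-I(\omega;p')=k\kappa-o(N).
\end{equation}
Comparing \eqref{eq:upper} and \eqref{eq:lower} we obtain $\kappa\leq\eps_i\log b$ for every $i$. Thus $\kappa=0$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:count}]
Suppose that the statement fails for some $\beta$, $M$, and $\eps$. Then along a sequence $n\to\infty$ there are functions $g_n$ for which the set in question meets at least $b^{(s+\eps)n}$ closed $b$-adic intervals of length $b^{-n}$. In each such interval choose a point of the set, together with an expansion of it that starts with the word of the interval. Extend the expansion by the zero past. We obtain a set $S_n\subset\Sigma$ whose elements have distinct words $\omega|_n$ and satisfy
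\[|Y(\omega)-\tilde g_n(t)|\leq\lambda^n,\quad\textrm{where } \tilde g_n=g_n+\Gamma_0.\]
The functions $\tilde g_n$ are $\beta$-H\"older continuous with a common constant $M'$.

For $\omega\in S_n$ and $0\leq j<n$ let $t^{(j)}=\sum_{i=1}^j\omega_ib^{-i}$, and with $A_j$ from \eqref{eq:An} let
\[Z_j=\lambda^{-j}\big(\tilde g_n(t^{(j)})-A_j\big).\]
Then $Z_j$ is a function of $\omega|_j$, and
\begin{equation}\label{eq:Z}
|Y(T^j\omega)-Z_j|\leq\lambda^{n-j}+M'b^{-(\beta-\alpha)j}.
\end{equation}
Let $\omega$ be uniform in $S_n$, and let $J$ be independent and uniform in $\{0,\dots,n-1\}$. Along a subsequence the law of $T^J\omega$ converges to an invariant measure $\nu$. By \eqref{eq:Z} and the continuity of $Y$, the pair $(T^J\omega,Z_J)$ converges in law to $(\omega,Y(\omega))$ under $\nu$.

Let $\ell\in\N$, and let $\iQ$ be a finite partition of $\R^d$ whose boundaries are null for the law of $Y$ under $\nu$. Then
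\begin{align*}
H_\nu(\omega_1\mid\omega_{-\ell},\dots,\omega_0,\iQ(Y))&=\lim_n H(\omega_{J+1}\mid\omega_{J-\ell},\dots,\omega_J,\iQ(Z_J))\\
&\geq\limsup_n\frac1n\sum_{j<n}H\big(\omega_{j+1}\,\big|\,\omega|_j\big)\\
&=\limsup_n\frac{\log|S_n|}{n}\geq(s+\eps)\log b.
\end{align*}
Letting $\ell\to\infty$ and refining $\iQ$, we obtain $\kappa(\nu)\geq(s+\eps)\log b$.

Every invariant set belongs to $\iF_0$ modulo null sets, so $\kappa(\nu)$ is the average of $\kappa$ over the ergodic components of $\nu$. As $D$ is closed and invariant, $\nu$ is carried by the sequences all of whose shifts satisfy $t\in D\cup\{0,1\}$. By Fact~\ref{f:Fu}, almost every component therefore has entropy at most $\dim_HD\cdot\log b$. Since $\chi=\alpha\log b$, Lemma~\ref{l:kappa} gives $\kappa(\nu)\leq s\log b$. This contradiction proves the theorem.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:main}]
Each of (i) and (ii) implies (iii), since $\dim W(D)\leq d$.

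Assume (iii). As $W$ is $\alpha$-H\"older continuous, $\dim W(A)\leq(1/\alpha)\dim A$ for all $A$. Fix $\eps>0$ and apply Theorem~\ref{t:count} to constant functions $g$. As $s=0$, the preimage in $D$ of any ball of radius $\lambda^n$ is covered by $Cb^{\eps n}$ intervals of length $b^{-n}$.

Let $E\subset\R^d$ and $a>\dim_HE$. Cover $E$ by arbitrarily small balls of radii $\lambda^{n_j}$ such that $\sum_j\lambda^{an_j}\leq1$. In the resulting cover of $W^{-1}(E)\cap D$, the sum of the lengths to the power $\alpha a+\eps$ is at most $C$. Hence $\dim_H(W^{-1}(E)\cap D)\leq\alpha\dim_HE$. Using balls of equal radii we obtain the same inequality for $\overline{\dim}_M$ and bounded sets $E$. Passing to countable covers of $E$ gives it for $\dim_P$. Taking $E=W(A)$ proves (i) and (ii).
\end{proof}

\begin{proof}[Proof of Corollary~\ref{c:real}]
We use Theorem~\ref{t:count} with $D=[0,1]$, so that $s=1-\alpha$.

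(i) We may assume that $\beta\leq1$. Then $W|_A$ extends to a $\beta$-H\"older continuous function $g$ on $[0,1]$, and $A\subset\{W=g\}$.

(ii) Let $\beta\in(\alpha,1)$. By \cite[Lemma~4.1]{BP1}, if a function has bounded variation on $A$, then $A$ is the union of a set of Hausdorff dimension at most $\beta$ and countably many sets on which the function is $\beta$-H\"older continuous. Apply (i) and let $\beta\to\alpha$.

(iii) On a $b$-adic interval $[x_0,x_0+b^{-m}]$ we have
\[W(x_0+b^{-m}x)=\lambda^m(W(x)+g(x)),\]
where $g$ is Lipschitz with a constant independent of $x_0$ and $m$. Let $R=b^{-m}$ and $r=b^{-m-k}$. By Theorem~\ref{t:count}, a horizontal strip of height $r^\alpha$ meets the graph over at most $Cb^{(1-\alpha+\eps)k}$ of the $b$-adic subintervals of length $r$.

Consider a square of side $R$ above $[x_0,x_0+R]$. It is covered by $\lceil R/r^\alpha\rceil$ such strips. Its part in one strip and above one subinterval is covered by $O(\min\{R,r^\alpha\}/r)$ squares of side $r$. So the graph inside it is covered by $O((R/r)^{2-\alpha+\eps})$ squares of side $r$, and the Assouad dimension is at most $2-\alpha$.

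Now take $k=\lfloor m(1-\alpha)/\alpha\rfloor$, so that a single strip covers the square. The lift of Lebesgue measure to the graph gives the square mass at most $Cb^{(1-\alpha+\eps)k}r=O(R^{2-\alpha-\eps/\alpha})$. By the mass distribution principle the Hausdorff dimension is at least $2-\alpha$.
\end{proof}

\section{Arbitrary bases and phases}\label{s:graph}

In this section $b>1$ is any real number, and we prove Theorem~\ref{t:graph}. The phases now take over the role of the past.

\begin{definition}
Let $\T=\R/\Z$, and let $\sigma$ be the left shift on $\T^{\Z}$. Let $\iota(t)=(b^nt)_{n\in\Z}\in\T^{\Z}$, and let $X$ be the closure of $\iota(\R)$. This is a compact group with $\sigma X=X$. For $\theta\in\T^{\Z}$ define
\[F_\theta(t)=\sum_{n\in\Z}\lambda^n\big(\cos2\pi(b^nt+\theta_n)-\cos2\pi\theta_n\big).\]
\end{definition}

The function $F_\theta(t)$ is jointly continuous, and the terms with $n<0$ add up to a Lipschitz function. Moreover
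\begin{equation}\label{eq:cocycle}
F_\theta(x+b^{-n}t)=F_\theta(x)+\lambda^nF_{\sigma^n(\theta+\iota(x))}(t).
\end{equation}
Let $U_i$ $(i\in\Z)$ be independent and uniform in $[0,1]$, and let
\[s_n=\sum_{i=1}^nb^{1-i}U_i,\qquad t_n=\sum_{i=1}^{\infty}b^{1-i}U_{n+i}.\]
Then $t_0=s_n+b^{-n}t_n$. The variables $t_0$ and $s_n$ $(n\geq1)$ have densities bounded by $1$. Starting from $\Theta_0=\theta$, define a Feller Markov chain on $\T^{\Z}$ by
\[\Theta_{n+1}=\sigma(\Theta_n+\iota(U_{n+1})),\quad\textrm{so that}\quad\Theta_n=\sigma^n(\theta+\iota(s_n)).\]
By \eqref{eq:cocycle}, the variable $Y=F_\theta(t_0)$ satisfies
\begin{equation}\label{eq:Yn}
Y=F_\theta(s_n)+\lambda^nF_{\Theta_n}(t_n).
\end{equation}
Let $h_n(\theta)=H([F_\theta(t_0)]_n)$. We will show that this entropy is nearly maximal for every $\theta$. The only arithmetic input is the following.

\begin{lemma}\label{l:xi}
There is a $\xi\in X$ such that $\xi_0\neq0$ and $\xi_n\to0$ exponentially as $n\to+\infty$.
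\end{lemma}

\begin{proof}
The annihilator of $X$ consists of the finitely supported integer sequences $(k_n)$ with $\sum k_nb^n=0$. If $b$ is transcendental then $X=\T^{\Z}$, and we let $\xi_0=1/2$ and $\xi_n=0$ for $n\neq0$.

Otherwise let $\sum_{i=0}^ma_ix^i$ be the minimal polynomial of $b$, with coprime integer coefficients. By Gauss's lemma and duality,
\[X=\Big\{\theta:\sum_{i=0}^ma_i\theta_{n+i}=0\textrm{ for all }n\in\Z\Big\}.\]
If $|a_0|\geq2$, let $\xi_0=1/a_0$ and $\xi_n=0$ for $n>0$, and solve the equations in $\T$ successively for $\xi_{-1},\xi_{-2},\dots$. If $|a_0|=1$, the product of the roots has modulus at most $1$. As $b>1$, there is a root $z$ with $0<|z|<1$, and we let $\xi_n=\frac12\re z^n$.
\end{proof}

\begin{lemma}\label{l:full}
If $m$ is a stationary law of the chain, then $\int h_n\,\mathrm{d}m=(1+o(1))\chi n$.
\end{lemma}

\begin{proof}
By ergodic decomposition and bounded convergence, we may assume that $m$ is an extreme stationary law.

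Consider a character $\theta\mapsto e(\sum k_j\theta_j)$ with $a=\sum k_jb^j\neq0$. Given $\Theta_0$, its expected value at $\Theta_n$ has modulus at most $|\E\,e(ab^nU_1)|$, which tends to $0$. So the Fourier coefficients of $m$ vanish at all characters that are non-trivial on $X$. Thus $m$ is invariant under translations by $X$, and by stationarity it is also $\sigma$-invariant.

Let $\Omega=\T^{\Z}\times[0,1]^{\Z}$, endowed with the product of $m$ and the law of $(U_i)$, and let
\[T(\theta,(U_i))=\big(\sigma(\theta+\iota(U_1)),(U_{i+1})\big),\qquad\iF_0=\sigma(\theta,\,U_i:i\leq0).\]
Then $T$ is the shift of the two-sided stationary chain $(\Theta_n,U_n)$, so it is invertible and ergodic. By \eqref{eq:Yn}, $Y=F_\theta(t_0)$ is a scaling variable, and $H([Y]_n\mid\iF_0)=\int h_n\,\mathrm{d}m$. We need to prove that $\dim_eY=1$. As $d=1$, this is immediate if Theorem~\ref{t:key}~(a) holds. So assume that (b) holds.

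Let $\eta\in X$ satisfy $\eta_n\to0$ as $n\to+\infty$, and couple $\omega=(\theta,(U_i))$ with $\omega'=(\theta+\eta,(U_i))$. Then $T^n\omega'$ is obtained from $T^n\omega$ by adding $\sigma^n\eta$ to the first coordinate, and $\sigma^n\eta\to0$. Translations by $X$ act continuously on $L^1(\Omega)$, so this coupling, used for every $N$, is asymptotic. Therefore
\begin{equation}\label{eq:eta}
H([F_{\theta+\eta}(t_0)]_N\mid[Y]_N,\iF_0)=o(N).
\end{equation}

We now combine such perturbations into smooth functions. Take $\xi$ from Lemma~\ref{l:xi}, and choose $r\in\N^+$ so large that $\sum_{n\in\Z}(\lambda b)^n|1-e(\xi_n)|^r<\infty$. For $j\in\N$ let
\begin{align*}
\psi_j(t)&=\sum_{l=0}^r(-1)^l\binom rlF_{\theta+l\sigma^{-j}\xi}(t)\\
&=\re\sum_{n\in\Z}\lambda^n(1-e(\xi_{n-j}))^re(\theta_n)\big(e(b^nt)-1\big).
\end{align*}
By the choice of $r$ this function is continuously differentiable, and
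\[\psi_j'(t_0)=(\lambda b)^j\,v(\Theta_j+\iota(t_j)),\quad\textrm{where}\quad v(\theta)=\re\sum_{n\in\Z}2\pi i(\lambda b)^n(1-e(\xi_n))^re(\theta_n).\]
The characters $e(\pm\theta_n)$ are pairwise distinct on $X$, and $\xi_0\neq0$. Hence the continuous function $v$ does not vanish identically on any coset of $X$. As $m$ is invariant under $X$, we have $v(\Theta_0+\iota(t_0))\neq0$ with positive probability. By the ergodicity of $T$,
\[J=\min\{j\in\N:\psi_j'(t_0)\neq0\}\]
is almost surely finite.

Fix $j_0$ and let $\Psi=(\psi_0(t_0),\dots,\psi_{j_0}(t_0))$. Its coordinates are fixed linear combinations of finitely many variables that satisfy \eqref{eq:eta}. Thus
\begin{equation}\label{eq:Psi}
H([\Psi]_N\mid\iF_0)\leq H([Y]_N\mid\iF_0)+o(N).
\end{equation}
Given $\iF_0$ and $J=j$, the law of $t_0$ is absolutely continuous and is carried by $\{\psi_j'\neq0\}$. So the conditional law of $\psi_j(t_0)$ is absolutely continuous, and its entropy at scale $\lambda^N$ is $(1+o(1))\chi N$. By Fatou's lemma,
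\[\liminf_{N\to\infty}\frac{H([\Psi]_N\mid\iF_0,J)}{\chi N}\geq\P(J\leq j_0).\]
Now \eqref{eq:Psi} gives $\dim_eY\geq\P(J\leq j_0)$, and we let $j_0\to\infty$.
\end{proof}

\begin{lemma}\label{l:uniform}
We have $\inf_\theta h_n(\theta)=(1+o(1))\chi n$.
\end{lemma}

\begin{proof}
The upper bound is clear. Suppose that for some $\eps>0$ and infinitely many $N$ there is a $\theta^N$ with $h_N(\theta^N)\leq(1-\eps)\chi N$. Using \eqref{eq:Yn}, the computation \eqref{eq:super} gives
\[h_{n+L}(\theta)-h_n(\theta)\geq\E_\theta\,h_L(\Theta_n)-O(1),\]
uniformly in $\theta$, $n$, and $L$. Summing over $n<N$ we obtain
\begin{equation}\label{eq:avg}
\frac1N\sum_{n<N}\E_{\theta^N}h_L(\Theta_n)\leq(1-\eps)\chi L+O(1)+O(L^2/N).
\end{equation}
Let $m$ be a subsequential limit of the averaged laws of $\Theta_0,\dots,\Theta_{N-1}$, the chain being started at $\theta^N$. Then $m$ is stationary. Averaging over translations of the grid replaces $h_L$ by a continuous function at distance $O(1)$ from it. Hence \eqref{eq:avg} implies that $\int h_L\,\mathrm{d}m\leq(1-\eps)\chi L+O(1)$ for all $L$, contrary to Lemma~\ref{l:full}.
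\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:graph}]
The upper bound follows from $\alpha$-H\"older continuity. Adding a Lipschitz function changes the graph by a bi-Lipschitz map. By \eqref{eq:cocycle} it is therefore enough to prove, for every $\theta\in\T^{\Z}$, that the graph of $F_\theta$ over $[0,b/(b-1)]$ has Hausdorff dimension at least $2-\alpha$. The random point $(t_0,Y)$ lies on this graph.

Let $B$ be the maximum of $|F_\vartheta(t)|$ over all $\vartheta\in\T^{\Z}$ and $t\in[0,b/(b-1)]$. Fix a small $\eps>0$. For $L\in\N^+$ call a pair $(\vartheta,x)$ \emph{bad} if
\[\P\big(|F_\vartheta(s_L)-F_\vartheta(x)|\leq2(B+1)\lambda^L\big)\geq\lambda^{(1-\eps)L},\]
and \emph{good} otherwise. For fixed $\vartheta$, the values $F_\vartheta(x)$ of bad pairs lie in $O(\lambda^{-(1-\eps)L})$ grid intervals of length $\lambda^L$. By \eqref{eq:Yn} and Fact~\ref{f:ent},
\[h_L(\vartheta)\leq\chi L-\eps\chi L\,\P((\vartheta,s_L)\textrm{ is bad})+O(1).\]
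So by Lemma~\ref{l:uniform} we can fix $L$ such that $\lambda^{-\eps L}\geq2$ and
\begin{equation}\label{eq:bad}
\P((\vartheta,s_L)\textrm{ is bad})\leq\eps\quad\textrm{for all }\vartheta.
\end{equation}

Start the chain at $\theta$, and let $\iG_i=\sigma(U_1,\dots,U_{iL})$. Let $x_i=\sum_{j=1}^Lb^{1-j}U_{iL+j}$, and call the index $i\geq0$ good or bad according to the pair $(\Theta_{iL},x_i)$. By \eqref{eq:bad} and the strong law for bounded martingale differences, there are an $n_0$ and an event $E$ of positive probability on which, for all $n\geq n_0$, at most $2\eps n$ of the indices $i<n$ are bad.

Let $Q$ be a square with small side $r$ whose center has ordinate $y$. Let $k$ and $n$ be the largest integers with $b^{-kL}\geq r$ and $\lambda^{nL}\geq r$. Then $k\leq n$, and $\lambda^{kL}$ is comparable to $r^\alpha$. If $(t_0,Y)\in Q$, then $s_{kL}$ lies in a fixed interval of length $O(r)$. This is a $\iG_k$-measurable event of probability $O(r)$. Furthermore, by \eqref{eq:Yn}, for each $i<n$ the $\iG_{i+1}$-measurable event
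\[E_i=\big\{|F_\theta(s_{(i+1)L})-y|\leq(B+1)\lambda^{(i+1)L}\big\}\]
occurs. By \eqref{eq:cocycle} we have
\[F_\theta(s_{(i+1)L})=F_\theta(s_{iL})+\lambda^{iL}F_{\Theta_{iL}}(x_i).\]
So, given $\iG_i$, the event $E_i$ confines $F_{\Theta_{iL}}(x_i)$ to an interval of length $2(B+1)\lambda^L$. The definition of good pairs yields
\[\P(E_i\textrm{ occurs and }i\textrm{ is good}\mid\iG_i)\leq\lambda^{(1-\eps)L}.\]
On $E$, at least $n-k-2\eps n$ of the indices in $[k,n)$ are good. Summing over the at most $2^n\leq r^{-\eps}$ possible sets of good indices, we obtain
\[\P(\{(t_0,Y)\in Q\}\cap E)\leq O(r)\,r^{-\eps}\lambda^{(1-\eps)L(n-k-2\eps n)}=O\big(r^{1-\eps+(1-\eps)(1-\alpha-2\eps)}\big).\]
Apply the mass distribution principle to the law of $(t_0,Y)$ conditioned on $E$. Letting $\eps\to0$ gives the lower bound $2-\alpha$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{ABMP} O.~Angel, R.~Balka, A.~M\'ath\'e, Y.~Peres, Restrictions of H\"older continuous functions, \textit{Trans. Amer. Math. Soc.} \textbf{370} (2018), 4223--4247.

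\bibitem{ABK} R.~Anttila, B.~B\'ar\'any, A.~K\"aenm\"aki, Level sets of prevalent H\"older functions, \textit{Proc. Amer. Math. Soc.} \textbf{153} (2025).

\bibitem{BP1} R.~Balka, Y.~Peres, Restrictions of Brownian motion, \textit{C. R. Math. Acad. Sci. Paris} \textbf{352} (2014), 1057--1061.

\bibitem{BP2} R.~Balka, Y.~Peres, Uniform dimension results for fractional Brownian motion, \textit{J. Fractal Geom.} \textbf{4} (2017), 147--183.

\bibitem{BBR} K.~Bara\'nski, B.~B\'ar\'any, J.~Romanowska, On the dimension of the graph of the classical Weierstrass function, \textit{Adv. Math.} \textbf{265} (2014), 32--59.

\bibitem{BHR} B.~B\'ar\'any, M.~Hochman, A.~Rapaport, Hausdorff dimension of planar self-affine sets and measures, \textit{Invent. Math.} \textbf{216} (2019), 601--659.

\bibitem{BKM} Z.~Buczolich, A.~K\"aenm\"aki, B.~Maga, Level sets of prevalent Weierstrass functions, preprint, 2025.

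\bibitem{Fa} K.~Falconer, \textit{Fractal geometry: mathematical foundations and applications}, second edition, Wiley, 2003.

\bibitem{FH} D.-J.~Feng, H.~Hu, Dimension theory of iterated function systems, \textit{Comm. Pure Appl. Math.} \textbf{62} (2009), 1435--1500.

\bibitem{Fr} J.~M.~Fraser, \textit{Assouad dimension and fractal geometry}, Cambridge University Press, 2021.

\bibitem{Fu1} H.~Furstenberg, Disjointness in ergodic theory, minimal sets, and a problem in Diophantine approximation, \textit{Math. Systems Theory} \textbf{1} (1967), 1--49.

\bibitem{Fu2} H.~Furstenberg, Ergodic fractal measures and dimension conservation, \textit{Ergodic Theory Dynam. Systems} \textbf{28} (2008), 405--422.

\bibitem{Ho} M.~Hochman, On self-similar sets with overlaps and inverse theorems for entropy, \textit{Ann. of Math.} \textbf{180} (2014), 773--822.

\bibitem{HS} M.~Hochman, P.~Shmerkin, Local entropy averages and projections of fractal measures, \textit{Ann. of Math.} \textbf{175} (2012), 1001--1059.

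\bibitem{Hu} B.~R.~Hunt, The Hausdorff dimension of graphs of Weierstrass functions, \textit{Proc. Amer. Math. Soc.} \textbf{126} (1998), 791--800.

\bibitem{KMY} J.~L.~Kaplan, J.~Mallet-Paret, J.~A.~Yorke, The Lyapunov dimension of a nowhere differentiable attracting torus, \textit{Ergodic Theory Dynam. Systems} \textbf{4} (1984), 261--281.

\bibitem{KS} A.~Katok, R.~J.~Spatzier, Invariant measures for higher-rank hyperbolic abelian actions, \textit{Ergodic Theory Dynam. Systems} \textbf{16} (1996), 751--778.

\bibitem{Ka} R.~Kaufman, Une propri\'et\'e m\'etrique du mouvement brownien, \textit{C. R. Acad. Sci. Paris} \textbf{268} (1969), 727--728.

\bibitem{Ma} B.~Mandelbrot, \textit{Fractals: form, chance, and dimension}, Freeman, 1977.

\bibitem{MP} D.~Monrad, L.~D.~Pitt, Local nondeterminism and Hausdorff dimension, in: \textit{Seminar on Stochastic Processes, 1986}, Birkh\"auser, 1987, 163--189.

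\bibitem{PU} F.~Przytycki, M.~Urba\'nski, On the Hausdorff dimension of some fractal sets, \textit{Studia Math.} \textbf{93} (1989), 155--186.

\bibitem{RS} H.~Ren, W.~Shen, A dichotomy for the Weierstrass-type functions, \textit{Invent. Math.} \textbf{226} (2021), 1057--1100.

\bibitem{RS2} H.~Ren, W.~Shen, The high-dimensional Weierstrass functions, preprint, 2024.

\bibitem{Sh} W.~Shen, Hausdorff dimension of the graphs of the classical Weierstrass functions, \textit{Math. Z.} \textbf{289} (2018), 223--266.

\bibitem{Shm} P.~Shmerkin, On Furstenberg's intersection conjecture, self-similar measures, and the $L^q$ norms of convolutions, \textit{Ann. of Math.} \textbf{189} (2019), 319--391.

\bibitem{Wu1} M.~Wu, A proof of Furstenberg's conjecture on the intersections of $\times p$- and $\times q$-invariant sets, \textit{Ann. of Math.} \textbf{189} (2019), 707--751.

\bibitem{Wu2} M.~Wu, Projection theorems with countably many exceptions and applications to the exact overlaps conjecture, preprint, 2025.

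\end{thebibliography}

\end{document}
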